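\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Remark}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}\newcommand{\oo}{\mathfrak o}
\newcommand{\Orb}{\mathcal O}\newcommand{\Nil}{\mathcal N}
\newcommand{\Wh}{\mathcal W}\newcommand{\He}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\vol}{vol}

\title{A Casselman--Shalika formula for every nilpotent orbit}
\author{Claude}
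\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $(U,\psi_e)$ be the Fourier coefficient attached to a nilpotent element $e$ of a split $p$-adic group, with $p$ large and $e$ of good reduction. The corresponding model is in general not unique. We compute the $(U,\psi_e)$-coefficient of the zonal spherical function for every such $e$. It is a graded trace on the ring of functions of a finite cover of the Barbasch--Vogan dual orbit, divided by the graded character of the dual nilpotent cone.
\end{abstract}
\maketitle

\begin{center}
Mathematics Subject Classification: 22E50 (11F70 20C08 17B08)
\end{center}

\tableofcontents

\section{Introduction}
Most unramified computations rest on a uniqueness theorem. For the Whittaker model one has the formula of Casselman and Shalika \cite{CS}, and there are analogues for many spherical varieties \cite{Sak}. However, a Fourier coefficient attached to a general nilpotent orbit gives an infinite-dimensional space of local functionals, and these methods do not apply to it.

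Piatetski-Shapiro and Rallis \cite{PSR} discovered that such a coefficient can still produce an Euler product; see also \cite{BFG}. Gurevich and Segal \cite{GS} obtained the standard $L$-function of $G_2$ in this way from the subregular coefficient, and Segal \cite{Seg} extended this to all \'etale cubic algebras. The global questions on $G_2$ behind that work are now being studied by means of triality \cite{DPW,Tak}. The local difficulty has remained: every non-unique model has needed its own calculation. In \cite{GS} the Fourier transform of a generating function is determined by a long comparison of exponential sums. Even the coefficients of degenerate Eisenstein series on $G_2$ take much work \cite{JR,Xi}.

In this paper we evaluate the basic unramified integral for all split groups and all nilpotent orbits. It is the integral of the zonal spherical function against the character $\psi_e$. For the regular orbit it equals $L(1,\pi,\Ad)^{-1}$ up to a constant. In general it is not a ratio of $L$-factors. We show that it is a graded trace on the ring of functions of a finite cover of the dual nilpotent orbit. The rational form of $e$ enters through a deck transformation of the cover. For the coefficient used in \cite{GS} this ring is that of the minimal nilpotent orbit of $\mathfrak{so}_8$, and the cubic algebra acts by triality.

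A relation of this kind is predicted by the $S$-duality of Nahm pole boundary conditions \cite{GW,CDT}. It has the shape of the local conjecture of Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV}, although the spaces involved are usually not hyperspherical. In type $A$ the duality was constructed in \cite{BFN}. For elements that are regular in a Levi subalgebra there is the Hall--Littlewood formula of \cite{CHMZ}. We know of no earlier general result for the other orbits, which include all non-regular distinguished ones.

The proof has three steps. First we show that the integral stabilizes on an explicit compact subgroup, by an argument descended from \cite{CS,MW,LM}. Next we express it through one representation of a finite Hecke algebra. The use of generalized Gelfand--Graev representations of parahoric quotients here follows \cite{BM97,CMO}. The resulting expression turns out to be a $q$-deformation of the character formula of Barbasch and Vogan \cite{BV} for unipotent representations of the complex dual group. The last step shows that it is a product of Kazhdan--Lusztig basis elements. Positivity then allows us to pass from $q=1$, where \cite{LMM} applies, to all $q$.

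In the last section we give a scalar criterion for a local integral with a non-unique model to be Eulerian. We also determine exactly which Fourier coefficients can be non-zero on the spherical vector of a representation of Arthur type. Our results concern functions: we do not prove an equivalence of categories, and we do not construct new global integrals.

\section{Preliminaries}
Let $F$ be a $p$-adic field with ring of integers $\oo$, uniformizer $\varpi$ and residue field $\mathbb F_q$. Fix a character $\psi$ of $F$ of conductor $\oo$. Throughout, $p$ exceeds a bound depending only on the root system.

\subsection{The group $G$}
Let $G$ be a simply connected simple Chevalley group, with maximal torus $T$, roots $\Phi$, Weyl group $W$ and Lie algebra $\g$. We also write $G$ for $G(F)$, and put $K=G(\oo)$. The Killing form $\langle\, ,\rangle$ is perfect on $\g(\oo)$. The dual group $G^\vee$ is adjoint. Its nilpotent cone $\Nil^\vee$ has dimension $2N$.

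For $t\in T^\vee$ let $\pi_t$ be the irreducible unramified representation with Satake parameter $t$, and $\omega_t$ its zonal spherical function. For a representation $V$ of $G^\vee$ let $A_V$ be the spherical Hecke operator with Satake transform $\tr V$.

We grade $\C[\g^\vee]$ by giving linear forms degree $1$. For a $\frac12\Z$-graded, finitely generated, equivariant $\C[\Nil^\vee]$-module $M$ put
\[
\ch M(t,v)=\sum_n v^{2n}\tr(t\mid M_n),\qquad b_M=\frac{\ch M}{\ch\C[\Nil^\vee]} .
\]
The quotient $b_M$ is a Laurent polynomial in $t$. For $p$-adic statements we take $v=q^{-1/2}$. By Macdonald's formula, the spherical Plancherel measure is
\begin{equation}\label{planch}
d\mu(t)=\ch\C[\Nil^\vee](t,q^{-1/2})\,dt ,
\end{equation}
where $dt$ is the Haar probability measure on a compact form of $G^\vee$.

\subsection{Fourier coefficients}
Let $\Orb$ be a geometric nilpotent orbit of $\g$ and $h$ its Dynkin cocharacter. It defines a grading $\g=\bigoplus\g_j$. Let $L$ be the centralizer of $h$, and let $U$ be the unipotent group with Lie algebra $\bigoplus_{j\ge2}\g_j$. We normalize $\vol U(\oo)=1$.

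Fix $e\in\g_{-2}(\oo)$ of \emph{good reduction}, meaning that its reduction $\bar e$ lies in the open $L$-orbit of $\g_{-2}$. A nilpotent element over a number field has this form at almost all places. The map $\ad\bar e$ is injective on $\g_j(\mathbb F_q)$ for $j\geq1$. Define
\[
\psi_e(u)=\psi(\langle e,\log u\rangle),\qquad u\in U .
\]
For real $r\ge1$ let $U_r$ be the compact subgroup generated by the elements $x_\alpha(a)\in U$ with $\val(a)\ge-r\alpha(h)/2$. These subgroups exhaust $U$.

\subsection{The dual cover}\label{ss:cover}
Put $\lambda=h/2$ and view it as an infinitesimal character for $\g^\vee$. Let $D$ be the quotient of the enveloping algebra of $\g^\vee$ by its maximal ideal with this infinitesimal character. Its associated variety is the closure of the Barbasch--Vogan dual orbit $\Orb^\vee$ \cite{BV}. Write $\dim\Orb^\vee=2d$.

We use the following theorem of Losev, Mason-Brown and Matvieievskyi (\cite[\S\S5, 6, 9]{LMM}, completed for exceptional types in \cite{MM}).

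\begin{Thm}\label{thm:LMM}
There are a connected finite $G^\vee$-equivariant cover $\widetilde\Orb^\vee\to\Orb^\vee$, a group $\Gamma$ of deck transformations, and a monoidal equivalence $V\mapsto X_V$ from representations of $\Gamma$ to Harish-Chandra $D$-bimodules for $G^\vee$. As a $G^\vee$-module, $X_V$ is isomorphic to
\[
M_V:=(\C[\widetilde\Orb^\vee]\otimes V)^\Gamma .
\]
\end{Thm}

The source works with the simply connected form of $G^\vee$, the maximal cover in the class dual to $\Orb$, and its full deck group. We have divided both by the center. The grading of $\C[\Orb^\vee]$ extends to a $\frac12\Z$-grading of $\C[\widetilde\Orb^\vee]$ \cite{BK}.

\subsection{The Iwahori--Hecke algebra}\label{ss:hecke}
Identify the apartment of $T$ with $X_*(T)\otimes\mathbb R$, so that $K$ fixes $0$. Let $W_a$ be the affine Weyl group, $W_\lambda$ the stabilizer of $\lambda$ in $W_a$, and $W_L$ the stabilizer of $0$ in $W_\lambda$. Then $W_\lambda$ is the Weyl group of $\g_\lambda=\bigoplus_{j\text{ even}}\g_j$. It is also the integral Weyl group of the infinitesimal character $\lambda$. The grading of $\g_\lambda$ is the Dynkin grading of an even nilpotent orbit $\Orb_\lambda\subset\g_\lambda$.

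Choose an alcove $\mathcal C$ whose closure contains the points $(1-\epsilon)\lambda$ for small $\epsilon\geq0$. It determines an Iwahori subgroup $I$ and simple reflections of $W_a$. Let $o$ be the vertex of $\mathcal C$ conjugate to $0$, and $W_o$ its stabilizer. Let $y_0$ be the shortest element with $y_0o=0$. No wall through $\lambda$ separates $\mathcal C$ from $y_0\mathcal C$. Hence $y_0$ is the minimal element of $W_\lambda y_0W_o$.

Let $\He$ be the Hecke algebra of $W_a$, with basis $H_w$ and relations $(H_s-v^{-1})(H_s+v)=0$. Its coefficients are the rational functions of $v$ with no pole on $v>0$. At $v=q^{-1/2}$ it is the Hecke algebra of $I$. Let $\He_\lambda$ be the subalgebra attached to $W_\lambda$. Let $\eps_o$ and $\eps_L$ be the idempotents of the trivial representations for $W_o$ and $W_L$. We identify $\eps_o\He\eps_o$ with $W$-invariant functions of $t$ by the Satake transform, and define
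\[
\Xi(a)=\eps_oH_{y_0^{-1}}\,a\,H_{y_0}\eps_o,\qquad a\in\He_\lambda .
\]
Since $H_{y_0}\eps_o=\eps_LH_{y_0}\eps_o$, we have $\Xi(a)=\Xi(\eps_La\eps_L)$.

Let $C_w$ be the Kazhdan--Lusztig basis with $C_s=H_s-v^{-1}$. To $y\in W_\lambda$ and to an irreducible representation $E$ of $W_\lambda$ one attaches special nilpotent orbits $\Orb(y)$ and $\Orb(E)$ of $\g_\lambda$. The fibers of $y\mapsto\Orb(y)$ are the two-sided cells. The identity and the trivial representation correspond to the zero orbit. We order orbits by closure, and use the following facts.
\begin{enumerate}
\item[(C1)] For an orbit $\Orb'$, the $C_y$ with $\Orb(y)\geq\Orb'$ span the sum of the blocks $\operatorname{End}(E)$ of $\He_\lambda$ with $\Orb(E)\geq\Orb'$. If $E$ has a vector fixed by the Weyl group of the Levi factor of a parabolic subalgebra, then $\Orb(E)$ meets its nilradical \cite[\S3]{BV}, \cite{Ge}.
\item[(C2)] The unipotent principal series representation attached to $E$ has wave front set $\Orb(E)$. In particular, it occurs in the generalized Gelfand--Graev representation of an orbit $\Orb'$ only if $\dim\Orb'\le\dim\Orb(E)$ \cite{Lu92,Tay}.
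\item[(C3)] Each isotypic component of a two-sided cell module is spanned by fixed rational combinations of the $C_y$, the same for all $v>0$. This follows from the commuting action of the asymptotic ring \cite[Ch.~18]{Lu03}.
\item[(C4)] At $v=1$, the longest element of $W_\lambda$ acts on a two-sided cell module by a signed permutation of the $C_y$ \cite{Ma}.
\end{enumerate}
Let $\mathcal E$ be the set of $E$ with $\Orb(E)=\Orb_\lambda$ and $\dim E^{W_L}=1$. Write $z_E\in\He_\lambda$ for the central idempotent of $E$.

\section{The Unipotent Integral}
We consider
\[
\Wh_e(t)=\lim_{r\to\infty}\int_{U_r}\omega_t(u)\overline{\psi_e(u)}\,du .
\]

\begin{Thm}\label{thm:main}
The limit exists for all $t\in T^\vee$. There is a conjugacy class $x(e)$ in $\Gamma$, depending only on $\bar e$, such that
\[
\Wh_e(t)=\frac{\sum_nq^{-n}\tr\big(t\,x(e)\mid\C[\widetilde\Orb^\vee]_n\big)}{\sum_nq^{-n}\tr\big(t\mid\C[\Nil^\vee]_n\big)} .
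\]
Equivalently, for every representation $V$ of $G^\vee$,
\begin{equation}\label{mult}
\int_UA_V(u)\overline{\psi_e(u)}\,du=\sum_nq^{-n}\tr\big(x(e)\mid\Hom_{G^\vee}(V,\C[\widetilde\Orb^\vee]_n)\big).
\end{equation}
\end{Thm}

\begin{Remark}
For $e=0$, formula \eqref{mult} is the identity between $A_V(1)$ and Kostant's generalized exponents. For regular $e$ the cover is a point, and $\Wh_e(t)=\det(1-q^{-1}t\mid\g^\vee)\prod_i(1-q^{-d_i})^{-1}$, where the $d_i$ are the degrees of $W$. The proof will show that both sides of the first formula are invariant under $t\mapsto t^{-1}$, and that $x(e)$ is conjugate to its inverse.
\end{Remark}

Theorem \ref{thm:main} is a consequence of the next three statements.

\begin{Thm}[Stabilization]\label{thm:stab}
Let $f$ be a function on $G$, bi-invariant under an open subgroup. Then $\int_{U_r}f\,\overline{\psi_e}\,du$ is independent of $r$ for large $r$. If $f$ is bi-$K$-invariant, it is independent of $r\geq1$.
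\end{Thm}

\begin{Thm}[Reduction to a finite group]\label{thm:finite}
There is $E(e)\in\mathcal E$, depending only on $\bar e$, such that $\Wh_e$ is a scalar multiple of $\Xi(z_{E(e)})$ at $v=q^{-1/2}$.
\end{Thm}

\begin{Thm}[Hecke algebra computation]\label{thm:hecke}
For each $E\in\mathcal E$ there is a conjugacy class $x_E$ in $\Gamma$ such that, for every $v>0$, the function $\Xi(z_E)$ is a scalar multiple of
\[
\sum_{V\in\operatorname{Irr}\Gamma}\tr V(x_E)\,b_{M_V}.
\]
The numbers $\tr V(x_E)$ are rational.
\end{Thm}

They are proved in Sections \ref{s:stab}, \ref{s:finite} and \ref{s:hecke}. Two auxiliary lemmas are left to the appendices.

\section{Stabilization}\label{s:stab}
\begin{proof}[Proof of Theorem \ref{thm:stab}]
Fix $r>1$ and put $\rho=r-1$. Denote by $G_\delta$ and $\g_{(\delta)}$ the Moy--Prasad filtrations at the point $r\lambda$. Thus $x_\alpha(a)$ has depth $\val(a)+r\alpha(h)/2$. Put $U^\delta=U\cap G_\delta$. Then $U^0=U_r$, and $U^{0+}=U_{r'}$ for $r'$ slightly smaller than $r$.

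There is a unique factorization $G_\rho=U^\rho Q$, compatible with the filtration. Here $Q$ is the ordered product of the depth $\rho$ parts of $T$ and of the root groups with $\alpha(h)\le1$. The coordinates occurring in $Q$ have valuation at least $\min(r-1,\frac r2-1)>-\frac12$. So $Q\subset K$, and $Q$ lies in any given open subgroup once $r$ is large.

The groups $U_r$ jump at a discrete set of values of $r$. It is therefore enough to prove the following: if $f$ is bi-invariant under $Q$, then
\[
\int_{u_0U^{0+}}f(u)\overline{\psi_e(u)}\,du=0\qquad\text{for } u_0\in U^0\setminus U^{0+}.
\]

The formula $\chi(Y)=\psi(\langle e,Y\rangle)$ defines a character of $\g_{(\rho)}/\g_{(\rho+)}\cong G_\rho/G_{\rho+}$. It agrees with $\psi_e$ on $U^\rho$ and is trivial on $Q$.

Modulo $U^{0+}$, write $u_0=\exp(\varpi^{-rj/2}Y+\cdots)$. Here $j\geq2$, the element $Y\in\g_j(\oo)$ has non-zero reduction, and the omitted terms have higher degree. The reduction of $[e,Y]$ is non-zero. So there is $Z\in\g_{2-j}(\oo)$, a root vector or an element of $\operatorname{Lie}T$, with
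\[
\psi(\varpi^{-1}\langle e,[Y,Z]\rangle)\ne1 .
\]
Let $y\in Q$ have leading term $\varpi^{rj/2-1}Z$, which has depth $\rho$. Then $c=\chi(u_0^{-1}yu_0)\ne1$.

For $u\in u_0U^{0+}$ factor $u^{-1}yu=u'y'$ with $u'\in U^\rho$ and $y'\in Q$, and put $\Theta(u)=uu'$. Since $yu=\Theta(u)y'$, we have $f(\Theta(u))=f(u)$. Since $G_{0+}$ acts trivially on $G_\rho/G_{\rho+}$, we have $\psi_e(\Theta(u))=c\,\psi_e(u)$.

If $n\in U^\delta$ with $\delta>0$, then $(un)'\equiv u'$ modulo $U^{\rho+\delta}$. Hence
\[
\Theta(u)^{-1}\Theta(un)\equiv n\pmod{U^{\rho+\delta}} .
\]
Thus $\Theta$ permutes the $U^\delta$-cosets in $u_0U^{0+}$ for every $\delta>0$, and so preserves the measure. The change of variables $\Theta$ multiplies the integral by $\bar c\neq1$. So the integral vanishes.
\end{proof}

\section[Derivation of the Main Theorem]{Derivation of the Main Theorem from Theorems \ref{thm:stab}--\ref{thm:hecke}}
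\begin{proof}[Proof of Theorem \ref{thm:main}]
The limit exists by Theorem \ref{thm:stab}. Put $x(e)=x_{E(e)}$. Theorems \ref{thm:finite} and \ref{thm:hecke} give $\Wh_e=c\,b$, where $c$ is a constant and $b$ is the quotient in the statement.

We integrate both sides against $d\mu$. Plancherel inversion gives $\int\omega_t\,d\mu(t)=1_K$, so $\int\Wh_e\,d\mu=\vol U(\oo)=1$. By \eqref{planch}, $\int b\,d\mu$ is the graded trace of $x(e)$ on $\C[\widetilde\Orb^\vee]^{G^\vee}=\C$, which is also $1$. Hence $c=1$.

Finally, $A_V=\int\tr V(t)\,\omega_{t^{-1}}\,d\mu(t)$. Integrating this identity over $U_1$ against $\overline{\psi_e}$ gives \eqref{mult}.
\end{proof}

\section{Reduction to a Finite Group}\label{s:finite}
\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $\mathcal K$ be the parahoric subgroup of the point $\lambda$, and $\mathcal K_+$ its pro-unipotent radical. The quotient $\mathsf G=\mathcal K/\mathcal K_+$ is a split finite reductive group with the root system of $\g_\lambda$.

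The image of $\mathcal K\cap K$ is the parabolic subgroup $\mathsf P^-$ with roots $\alpha(h)\le0$. Its preimage $\mathcal P$ contains $I$. The image of $U_1$ is the unipotent radical $\mathsf U$ of the opposite parabolic. The character $\psi_e$ descends to $\mathsf U$. The representation it induces is the generalized Gelfand--Graev representation of $\mathsf G$ attached to the even element $\bar e$.

Write $\eps_J$ for the Haar probability measure of a compact group $J$. Write $\eps_\psi$ for the idempotent $\overline{\psi_e}\,\eps_{U_1}$. By Theorem \ref{thm:stab}, $\Wh_e$ is $\vol(U_1)$ times the Satake transform of $\eps_K\eps_\psi\eps_K$.

The factorization of Section \ref{s:stab}, taken at $r=1$ and depth $0+$, shows that $\mathcal K_+\subset(U_1\cap\mathcal K_+)K$. The character $\psi_e$ is trivial on $U_1\cap\mathcal K_+$. Also $\mathcal PK=\mathcal K_+K=IK$. Therefore
\[
\eps_K\eps_\psi\eps_K=\eps_K\,\gamma\,\eps_K,\qquad\gamma=\eps_{\mathcal P}\,\eps_\psi\,\eps_{\mathcal P}.
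\]

By Lemma \ref{lem:unique}, the $(\mathsf U,\psi_e)$-eigenspace of $\Ind_{\mathsf P^-}^{\mathsf G}1$ is one-dimensional. So exactly one irreducible constituent contains $\psi_e$, and that constituent has multiplicity one. Let $E=E(e)$ be the corresponding representation of $W_\lambda$. Then $\dim E^{W_L}=1$.

By (C1), $\Orb(E)$ meets the nilradical of the parabolic of $\Orb_\lambda$, so $\Orb(E)\le\Orb_\lambda$. By (C2), $\dim\Orb(E)\geq\dim\Orb_\lambda$. Thus $E\in\mathcal E$.

The element $\gamma$ acts by zero on every other irreducible representation of $\mathsf G$. It is therefore a multiple of $z_E\eps_L$.

Finally, $K$ is the conjugate by $y_0$ of the stabilizer $K_o$ of $o$. The measure $\eps_I\,y_0\,\eps_{K_o}$ is a multiple of $H_{y_0}\eps_o$. Conjugating $\eps_K\gamma\eps_K$ by $y_0$ thus gives a multiple of $\Xi(z_E)$.
\end{proof}

\section{Hecke Algebra Computation}\label{s:hecke}
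Let $\mathfrak c$ be the two-sided cell of $W_\lambda$ with orbit $\Orb_\lambda$. Let $\mathcal J$ be the span of the $C_y$ with $\Orb(y)\ge\Orb_\lambda$, and $\mathcal J'$ the span of those with $\Orb(y)>\Orb_\lambda$. By (C1) these are ideals, and $\eps_L\mathcal J'=0$. We first compute $\Xi(C_y)$ for $y\in\mathfrak c$.

\subsection{The canonical basis}
For $z\in W_a$ put $B_z=\eps_oC_z\eps_o$. This vanishes unless $z$ is minimal in $W_ozW_o$. The remaining $B_z$ form a basis of $\eps_o\He\eps_o$, also at $v=1$, and satisfy $B_z(t,v^{-1})=B_z(t,v)$.

The graded equivariant Grothendieck group of $\Nil^\vee$ is spanned by the direct images of the line bundles $\mathcal L_\nu$ on the Springer resolution. The functions $b_M$ of these direct images are the Hall--Littlewood functions appearing in Macdonald's formula. A theorem of Bezrukavnikov \cite{Be03,Be06}, conjectured in \cite{Os}, states that a simple graded perverse coherent sheaf $M$ on $\Nil^\vee$ has $b_M=\pm v^nB_z$ for some $n$ and $z$. Sheaves that do not differ by a shift of grading give different $z$.

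At $v=1$ the function attached to $\mathcal L_\nu$ is $|W|^{-1}\sum_{w}e^{w\nu}$, and the associated virtual $G^\vee$-module is $\Ind_{T^\vee}^{G^\vee}e^\nu$. Through this rule, $b_M(t,1)$ and the $G^\vee$-module $M$ determine each other.

Let $A$ be the component group of a stabilizer on $\Orb^\vee$. For $\sigma\in\operatorname{Irr}A$ let $M^\sigma$ be the graded module of sections of the corresponding local system on $\Orb^\vee$.

\begin{Lem}\label{lem:canonical}
We have $b_{M^\sigma}=\pm v^{N-d}B_{z(\sigma)}$, where the $z(\sigma)$ are distinct. This function is invariant under $t\mapsto t^{-1}$.
\end{Lem}
\begin{proof}
The ring of functions on the universal equivariant cover of $\Orb^\vee$ is Gorenstein with rational singularities \cite{Br}. Its direct summand $M^\sigma$ is therefore a maximal Cohen--Macaulay module on $\overline{\Orb^\vee}$.

Along a boundary orbit of codimension $k$, the derived restriction of $M^\sigma$ lies in degrees $\le0$, and the local cohomology lies in degrees $\geq k$. Since $0<k/2<k$, a cohomological shift of $M^\sigma$ is a simple perverse coherent sheaf. So $b_{M^\sigma}=\pm v^nB_z$ for some $n$ and $z$.

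The canonical module of the cover is generated by the top power of the symplectic form, which is invariant and has degree $d$. The representation $\sigma$ is self-dual, because $A$ is an elementary abelian $2$-group or a symmetric group. Applying graded local duality to $M^\sigma$ and to $\C[\Nil^\vee]$ gives
\[
b_{M^\sigma}(t^{-1},v^{-1})=v^{2(d-N)}b_{M^\sigma}(t,v).
\]
This reads $B_z(t^{-1},v)=v^{2(n+d-N)}B_z(t,v)$. Using this identity twice shows that $n=N-d$.
\end{proof}

\subsection{A product of basis elements}
\begin{Lem}\label{lem:clean}
For $y\in\mathfrak c$ we have $\Xi(C_y)=\eps_oC_{y_0^{-1}}C_yC_{y_0}\eps_o$.
\end{Lem}
\begin{proof}
The difference $C_{y_0}-H_{y_0}$ is a combination of the $H_z$ with $z<y_0$. The cell $\mathfrak c$ is stable under inversion. So it suffices to prove that $C_yH_z\eps_o=0$ for $z<y_0$.

Put $\nu=zo-\lambda$. We claim that $|\nu|<|\lambda|$. Suppose that $z'<z''$ differ by a reflection on the left. The wall of this reflection separates $\mathcal C$ from $z''\mathcal C$, so $|z'o-\lambda|\le|z''o-\lambda|$. Equality holds only if the wall contains $\lambda$ or $z''o$, and then $z'$ and $z''$ lie in one $(W_\lambda,W_o)$-double coset. Apply this along a chain from $z$ to $y_0$. As $y_0$ is minimal in its double coset, at least one inequality is strict. This proves the claim.

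The vector $H_z\eps_o$ lies in an $\He_\lambda$-module induced from the trivial representation of a parabolic subgroup conjugate to the stabilizer of $zo$. The roots of $\g_\lambda$ are integral on $\nu$. Suppose that $C_y$ acts non-trivially on this module. Then by (C1) some element $e'$ of the complex orbit $\Orb$ lies in the sum of the eigenspaces of $\nu$ with eigenvalues $\geq1$.

We show that this forces $|\nu|\geq|\lambda|$, by the usual optimality argument \cite{Ke}. Complete $e'$ to an $\mathfrak{sl}_2$-triple $(e',h',f')$. Choose a compact real form for which $f'$ is the adjoint of $e'$. Conjugating $\nu$ inside its parabolic subgroup, we may take it to be self-adjoint. Then
\[
\langle\nu,h'\rangle=\langle[\nu,e'],f'\rangle\geq\langle e',f'\rangle=\tfrac12\langle h',h'\rangle .
\]
Hence $|\nu|\geq|h'|/2=|\lambda|$, which contradicts the claim.
\end{proof}

\subsection{The value at $v=1$}
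For $w\in W_\lambda$ let $R(w)$ be the class of the principal series bimodule $X(\lambda,w\lambda)$. Extend $R$ linearly to $\Q[W_\lambda]$. It factors through $a\mapsto\eps_La\eps_L$, and is injective on $\eps_L\Q[W_\lambda]\eps_L$.

As a $G^\vee$-module, $X(\lambda,w\lambda)$ is $\Ind_{T^\vee}^{G^\vee}e^{\lambda-w\lambda}$. On the other hand, $y_0^{-1}wy_0$ moves $o$ by a vector that is $W$-conjugate to $\lambda-w\lambda$. Therefore
\begin{equation}\label{v1}
\Xi(a)|_{v=1}\ \text{ corresponds to the virtual $G^\vee$-module }R(a).
\end{equation}
The opposite sign convention for weights amounts to exchanging the left and right actions on bimodules, which affects nothing below.

\begin{Lem}\label{lem:v1}
Let $v=1$.
\begin{enumerate}
\item For $y\in\mathfrak c$, the class $R(C_y)$ is either zero or $\pm X_V$ with $V$ irreducible.
\item For $E\in\mathcal E$ there is a conjugacy class $x_E$ in $\Gamma$ such that $R(z_E)$ is a non-zero multiple of $\sum_V\tr V(x_E)X_V$.
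\end{enumerate}
\end{Lem}
\begin{proof}
(1) Let $w_\lambda$ be the longest element of $W_\lambda$. By the Kazhdan--Lusztig character formula and the translation principle (see \cite[\S\S3, 5]{BV} and \cite{So}), each $R(C_yw_\lambda)$ is zero or irreducible. Every irreducible bimodule with infinitesimal character $(\lambda,\lambda)$ is obtained once in this way.

The Gelfand--Kirillov dimension decreases strictly as $\Orb(y)$ increases, and $\eps_LC_y=0$ unless $\Orb(y)\le\Orb_\lambda$. So the irreducible $D$-bimodules are the non-zero $R(C_yw_\lambda)$ with $y\in\mathfrak c$. Since $R$ kills $\mathcal J'$, the assertion follows from (C4) and Theorem \ref{thm:LMM}.

(2) Let $\lambda'$ be a regular dominant translate of $\lambda$ by the root lattice of $G^\vee$. Consider the Harish-Chandra bimodules that are $D$-modules on the left and have generalized infinitesimal character $\lambda'$ on the right. By the same character formula, their rational Grothendieck group is $\eps_L\mathcal J$. Coherent continuation acts on it by right multiplication. Translation from $\lambda'$ to $\lambda$ is right multiplication by $\eps_L$.

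The bimodule $X_V$ has a dual by Theorem \ref{thm:LMM}, so the functor $X_V\otimes_D-$ is exact. It commutes with translation functors on the right, and hence with coherent continuation. The representation $E$ occurs in $\eps_L\mathcal J$ with multiplicity $\dim E^{W_L}=1$. So $X_V$ acts on the $E$-component by a scalar.

Translation to $\lambda$ maps this component onto the line spanned by $R(z_E)\neq0$. Thus $R(z_E)$ is a common eigenvector for multiplication in the representation ring of $\Gamma$. Such a vector is a multiple of the characteristic function of a conjugacy class. This gives the stated form. The numbers $\tr V(x_E)$ are rational because $R(z_E)$ is.
\end{proof}

\subsection{Positivity}
\begin{Prop}\label{prop:pos}
Let $y\in\mathfrak c$. If $R(C_y)=0$, then $\Xi(C_y)=0$. If $R(C_y)=\epsilon X_V$ with $\epsilon=\pm1$, then
\[
\Xi(C_y)=\epsilon\,v^{d-N}\,b_{M_V}.
\]
\end{Prop}
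\begin{proof}
By Lemma \ref{lem:clean} and the positivity of structure constants in affine Hecke algebras \cite{Lu85},
\[
\Xi(C_y)=\sum_zk_z(-v)\,B_z .
\]
Here each $k_z$ is a Laurent polynomial with non-negative integer coefficients. It is invariant under $v\mapsto v^{-1}$, and all its exponents have the same parity. In particular $|k_z(-1)|=k_z(1)$.

If $R(C_y)=0$, then \eqref{v1} gives $k_z(1)=0$ for all $z$. So all $k_z$ vanish.

Otherwise, by Lemma \ref{lem:free}, $M_V=\bigoplus_{\sigma\in\Sigma}M^\sigma$ for a set $\Sigma$ of distinct irreducible representations of $A$. By \eqref{v1} and Lemma \ref{lem:canonical}, $k_z(1)=1$ when $z=z(\sigma)$ with $\sigma\in\Sigma$, and $k_z(1)=0$ for all other $z$. A polynomial $k_z$ as above with $k_z(1)=1$ is the constant $1$. Hence
\[
\Xi(C_y)=\sum_{\sigma\in\Sigma}B_{z(\sigma)}=v^{d-N}\sum_{\sigma\in\Sigma}\pm\, b_{M^\sigma}.
\]
Setting $v=1$ shows that all the signs are equal to $\epsilon$.
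\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hecke}]
The map $a\mapsto\eps_La\eps_L$ is defined on the cell module $\mathcal J/\mathcal J'$. It sends the $E$-isotypic component onto the line spanned by $z_E\eps_L$. It kills $C_y$ unless $y$ is minimal in $W_LyW_L$. The images of the remaining $C_y$ are linearly independent for every $v>0$.

By (C3) we may therefore choose $a=\sum_{y\in\mathfrak c}c_yC_y$, with constants $c_y\in\Q$, such that $\eps_La\eps_L$ spans this line for every $v>0$. Then $\Xi(z_E)$ is a multiple of $\Xi(a)$.

At $v=1$ write $R(a)=\sum_Vn_VX_V$. By Lemma \ref{lem:v1}, the $n_V$ are proportional to the numbers $\tr V(x_E)$. By Proposition \ref{prop:pos}, $\Xi(a)=v^{d-N}\sum_Vn_Vb_{M_V}$ for every $v$.
\end{proof}

\section{Applications}
\subsection{Eulerian integrals with non-unique models}
Let $\pi$ be a smooth unitary representation of $G$, and let $P_r$ be the orthogonal projection on the $\psi_e$-eigenspace of $U_r$. By Theorem \ref{thm:stab}, the expression
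\[
(\xi,\xi')_e=\int_{U_r}\langle\pi(u)\xi,\xi'\rangle\overline{\psi_e(u)}\,du=\vol(U_r)\,\langle P_r\xi,P_r\xi'\rangle
\]
is independent of $r$ for large $r$. A vector has zero image in the twisted Jacquet module $\pi_{U,\psi_e}$ exactly when $P_r\xi=0$ for large $r$. So $(\, ,)_e$ is a \emph{positive definite} form on $\pi_{U,\psi_e}$. If $\pi=\pi_t$ and $\xi_0$ is a spherical unit vector, then $(\xi_0,\xi_0)_e=\Wh_e(t)$.

Let $\phi$ be a function on $G/K$, compactly supported modulo $U$, with $\phi(ug)=\overline{\psi_e(u)}\phi(g)$. In the integrals of \cite{PSR,GS}, the local function is a power series in $q^{-s}$ whose coefficients are of this kind. Put
\[
\xi_\phi=\int_{U\backslash G}\phi(g)\pi_t(g)\xi_0\,dg\in(\pi_t)_{U,\psi_e}.
\]

\begin{Cor}
Assume that $\pi_t$ is unitary and $\Wh_e(t)\ne0$. The following are equivalent.
\begin{enumerate}
\item There is a scalar $\Lambda$ such that $\int_{U\backslash G}\phi(g)\,l(\pi_t(g)\xi_0)\,dg=\Lambda\, l(\xi_0)$ for every $l\in\Hom_U(\pi_t,\psi_e)$.
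\item $|(\xi_\phi,\xi_0)_e|^2=(\xi_\phi,\xi_\phi)_e\,\Wh_e(t)$.
\end{enumerate}
When they hold, $\Lambda=(\xi_\phi,\xi_0)_e/\Wh_e(t)$.
\end{Cor}
\begin{proof}
Condition (1) says that $\xi_\phi=\Lambda\xi_0$ in the twisted Jacquet module. This is the case of equality in the Cauchy--Schwarz inequality.
\end{proof}

Thus an identity for infinitely many functionals becomes a single identity between integrals of $\omega_t$. Theorem \ref{thm:main} supplies the factor that is common to all $\phi$.

\subsection{Representations of Arthur type}
Let $(e',h',f')$ be an $\mathfrak{sl}_2$-triple in $\g^\vee$. Let $y$ lie in a compact subgroup of its centralizer, and put $t=y\,q^{h'/2}$. The representation $\pi_t$ is unitary \cite{BM93}.

The variety $Z=\operatorname{Spec}\C[\widetilde\Orb^\vee]$ is finite over $\overline{\Orb^\vee}$. Both $y$ and $\Gamma$ act on its fiber $Z_{e'}$, a finite set that is empty when $e'\notin\overline{\Orb^\vee}$.

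\begin{Cor}\label{cor:arthur}
There is $l\in\Hom_U(\pi_t,\psi_e)$ with $l(\xi_0)\ne0$ if and only if $y\,x(e)$ has a fixed point in $Z_{e'}$.
\end{Cor}
\begin{proof}
By positive definiteness, such an $l$ exists if and only if $\Wh_e(t)\neq0$.

Let $\tau$ be the automorphism of $Z$ obtained by composing $t$, $x(e)$ and dilation by $q^{-1}$. It covers the linear map $q^{-1}\Ad(t)$ of $\g^\vee$, which fixes $e'$. Take an equivariant finite free resolution of $\C[Z]$ over $\C[\g^\vee]$. By Theorem \ref{thm:main}, $\Wh_e(t)\prod_i(1-q^{-d_i})$ is the alternating trace of $\tau$ on the fiber of this resolution at $0$. This equals the alternating trace on the fiber at $e'$.

The Slodowy slice $S=e'+\ker\ad f'$ is transversal to the orbits. The resolution therefore restricts to a resolution of $\C[Z_S]$, where $Z_S$ is the preimage of $S$. Hence
\[
\Wh_e(t)\prod_i(1-q^{-d_i})=\det(1-\tau\mid\ker\ad f')\,\tr(\tau\mid\C[Z_S]).
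\]
The eigenvalues in the determinant have absolute value at most $q^{-1}$, so the determinant is non-zero.

The contracting action on $S$ lifts to $Z_S$. The connected components of $Z_S$ are cones, one for each point of $Z_{e'}$. A component moved by $y\,x(e)$ contributes $0$ to the trace. A fixed component contributes $1+O(q^{-1/2})$, with a constant depending only on the root system. Since $q$ is large, the trace is non-zero exactly when some component is fixed.
\end{proof}

The necessity of $e'\in\overline{\Orb^\vee}$ is the familiar upper bound on wave front sets; compare \cite{CMO}. Corollary \ref{cor:arthur} adds the converse, the dependence on the rational form of $e$, and the fact that the spherical vector is a test vector.

\subsection{The subregular coefficient of $G_2$}
Let $G=G_2$, and let $U$ be the Heisenberg subgroup. An element $e$ of good reduction is a binary cubic form that defines an unramified \'etale cubic algebra. Let $\mathrm{Fr}\in S_3$ be its Frobenius class, and let $m$ be the number of roots of $\bar e$ in $\mathbb P^1(\mathbb F_q)$.

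For the seven-dimensional representation we have $A_{\mathrm{st}}=q^{-3}(1_K+1_{K\omega_1(\varpi)K})$. By the coset decomposition of \cite{GGS}, recalled in \cite[Appendix A]{GS}, the support of $A_{\mathrm{st}}$ in $U/U(\oo)$ consists of $q$ points over each $\mathbb F_q$-point of the affine cone over the twisted cubic. Summing the character over the $q+1$ lines of this cone gives
\[
\int_UA_{\mathrm{st}}\,\overline{\psi_e}\,du=q^{-2}\big(1+qm-(q+1)\big)=q^{-1}(m-1).
\]

The dual orbit is again subregular, and $A=S_3$. The integral takes three different values, so $\Gamma$ has at least three conjugacy classes. This forces $\Gamma=S_3$ and makes the cover universal. Hence $Z$ is the closure of the minimal nilpotent orbit of $\mathfrak{so}_8$, with $S_3$ acting by triality \cite{BK}.

As a $G_2\times S_3$-module, $\mathfrak{so}_8=\g_2\oplus(\mathrm{st}\otimes\C^2)$, where $\C^2$ is the reflection representation. Comparing with \eqref{mult} gives $x(e)=\mathrm{Fr}$. Let $V_{n\theta}$ be the $n$-th Cartan power of the adjoint representation of $\mathfrak{so}_8$. We obtain
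\[
\Wh_e(t)=\frac{\det(1-q^{-1}t\mid\g_2)}{(1-q^{-2})(1-q^{-6})}\sum_{n\geq0}q^{-n}\tr(t\cdot\mathrm{Fr}\mid V_{n\theta}).
\]

Let $\Delta(\cdot,s)=\sum_nA_{\mathrm{Sym}^n\mathrm{st}}\,q^{-ns}$ be the generating function of \cite{GS}. For the split algebra, \eqref{mult} says that its Fourier transform at the identity is the bigraded Hilbert series of $\C[\mathrm{st}\times Z]^{G_2}$. The value found in \cite{GS} is $\zeta(2s)\zeta(s+1)^2$. Its three factors correspond to the quadratic form on $\mathrm{st}$ and to the two pairings of $\mathrm{st}$ with $\mathfrak{so}_8$.

\appendix
\section{Uniqueness over the Residue Field}
\begin{Lem}\label{lem:unique}
The $(\mathsf U,\psi_e)$-eigenspace of $\Ind_{\mathsf P^-}^{\mathsf G}1$ is one-dimensional.
\end{Lem}
\begin{proof}
The open orbit $\mathsf U\mathsf P^-/\mathsf P^-$ is free and contributes one dimension. Every other $\mathsf U$-orbit contains a point $lw\mathsf P^-$ with $l\in L(\mathbb F_q)$ and $w\in W_\lambda\setminus W_L$. We must show that $\psi_e$ is non-trivial on the stabilizer of this point.

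Write $\mathfrak p^\pm$ for the two opposite parabolic subalgebras of $\g_\lambda$, and $\mathfrak n^\pm$ for their nilradicals. It suffices to show that no element of the open $L$-orbit of $\g_{-2}$ is orthogonal to $\mathfrak n^+\cap\Ad(w)\mathfrak p^-$. This is a finite list of statements about schemes over $\Z$. As $p$ is large, we may prove them over $\C$.

Suppose that $e$ is such an element. Then $e\in\mathfrak p^++\Ad(w)\mathfrak n^-$, so $e+\mathfrak p^+$ meets $\Ad(w)\mathfrak n^-\subset\overline{\Orb_\lambda}$. Every element of $e+\mathfrak p^+$ is conjugate under $\exp\mathfrak n^+$ to an element of the Slodowy slice at $e$ \cite{GG}. This slice meets $\overline{\Orb_\lambda}$ only in $e$. Hence $e\in\Ad(uw)\mathfrak n^-$ for some $u\in\exp\mathfrak n^+$.

The Jacobson--Morozov resolution of $\overline{\Orb_\lambda}$ is an isomorphism over $\Orb_\lambda$. So $\mathfrak p^-$ is the only conjugate of $\mathfrak p^-$ whose nilradical contains $e$. Thus $uw$ normalizes $\mathfrak p^-$. This gives $w\in W_L$, a contradiction.
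\end{proof}

\section{Multiplicity One for the Local Systems}
\begin{Lem}\label{lem:free}
For irreducible $V$, the module $M_V$ is a sum of distinct modules $M^\sigma$.
\end{Lem}
\begin{proof}
Let $A_1\subset A$ be the subgroup that defines the cover, and write $\Gamma=A_2/A_1$. The module $M_V$ corresponds to $\Ind_{A_2}^AV$, and we must show that this representation is multiplicity free. By \S\ref{ss:cover}, $A_2$ is the image in $A$ of the normalizer of a subgroup of the fundamental group $\pi_1(\Orb^\vee)$.

The group $A$ is abelian, or is one of $S_3$, $S_4$, $S_5$. In the abelian case there is nothing to prove.

Let $A=S_3$. Then $A_2\neq1$, since a central subgroup of $\pi_1(\Orb^\vee)$ is normal. An irreducible representation of a non-trivial subgroup of $S_3$ induces to a multiplicity free one.

In the last two cases $G^\vee$ has type $F_4$ or $E_8$, and $A_2$ is the normalizer of $A_1$ in $A$. The proper normalizers are the following.
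\begin{itemize}
\item In $S_4$: the groups $S_3$ and $S_2\times S_2$, and the dihedral group of order $8$.
\item In $S_5$: the groups $S_4$ and $S_3\times S_2$, the dihedral group of order $8$, and the Frobenius group of order $20$.
\end{itemize}
For the Young subgroups the assertion is Pieri's rule.

For the dihedral and Frobenius groups, $A_1$ is a non-trivial normal subgroup of $A_2$. So $V$ is a character. The Frobenius group has two double cosets in $S_5$. The endomorphism algebra of the induced representation therefore has dimension at most $2$, and is commutative.

The four characters of the dihedral group induce to the representations
\[
[4]+[2^2],\qquad[3,1],\qquad[2,1^2],\qquad[2^2]+[1^4]
\]
of $S_4$. By Pieri's rule each of these remains multiplicity free after induction to $S_5$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BM93} D.~Barbasch and A.~Moy. Reduction to real infinitesimal character in affine Hecke algebras. \emph{J. Amer. Math. Soc.} 6, 1993.
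\bibitem{BM97} D.~Barbasch and A.~Moy. Local character expansions. \emph{Ann. Sci. \'Ecole Norm. Sup.} 30, 1997.
\bibitem{BV} D.~Barbasch and D.~Vogan. Unipotent representations of complex semisimple groups. \emph{Ann. of Math.} 121, 1985.
\bibitem{BZSV} D.~Ben-Zvi, Y.~Sakellaridis and A.~Venkatesh. Relative Langlands duality. arXiv:2409.04677.
\bibitem{Be03} R.~Bezrukavnikov. Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone. \emph{Represent. Theory} 7, 2003.
\bibitem{Be06} R.~Bezrukavnikov. Cohomology of tilting modules over quantum groups and $t$-structures on derived categories of coherent sheaves. \emph{Invent. Math.} 166, 2006.
\bibitem{BFN} A.~Braverman, M.~Finkelberg and H.~Nakajima. Ring objects in the equivariant derived Satake category from Coulomb branches. \emph{Adv. Theor. Math. Phys.} 23, 2019.
\bibitem{Br} A.~Broer. Decomposition varieties in semisimple Lie algebras. \emph{Canad. J. Math.} 50, 1998.
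\bibitem{BK} R.~Brylinski and B.~Kostant. Nilpotent orbits, normality, and Hamiltonian group actions. \emph{J. Amer. Math. Soc.} 7, 1994.
\bibitem{BFG} D.~Bump, M.~Furusawa and D.~Ginzburg. Non-unique models in the Rankin--Selberg method. \emph{J. Reine Angew. Math.} 468, 1995.
\bibitem{CS} W.~Casselman and J.~Shalika. The unramified principal series of $p$-adic groups II. \emph{Compositio Math.} 41, 1980.
\bibitem{CDT} O.~Chacaltana, J.~Distler and Y.~Tachikawa. Nilpotent orbits and codimension-two defects of 6d $\mathcal N=(2,0)$ theories. \emph{Internat. J. Modern Phys. A} 28, 2013.
\bibitem{CMO} D.~Ciubotaru, L.~Mason-Brown and E.~Okada. Wavefront sets of unipotent representations of reductive $p$-adic groups I. arXiv:2112.14354.
\bibitem{CHMZ} S.~Cremonesi, A.~Hanany, N.~Mekareeya and A.~Zaffaroni. Coulomb branch Hilbert series and Hall--Littlewood polynomials. \emph{J. High Energy Phys.}, 2014.
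\bibitem{DPW} T.~Du, Z.~Peng and H.~Wan. The triality of the twisted discrete trace formula for PGSO(8). arXiv:2603.18763.
\bibitem{GW} D.~Gaiotto and E.~Witten. $S$-duality of boundary conditions in $\mathcal N=4$ super Yang--Mills theory. \emph{Adv. Theor. Math. Phys.} 13, 2009.
\bibitem{GG} W.~L. Gan and V.~Ginzburg. Quantization of Slodowy slices. \emph{Int. Math. Res. Not.}, 2002.
\bibitem{GGS} W.~T. Gan, B.~Gross and G.~Savin. Fourier coefficients of modular forms on $G_2$. \emph{Duke Math. J.} 115, 2002.
\bibitem{Ge} M.~Geck. On the Kazhdan--Lusztig order on cells and families. \emph{Comment. Math. Helv.} 87, 2012.
\bibitem{GS} N.~Gurevich and A.~Segal. The Rankin--Selberg integral with a non-unique model for the standard $\mathcal L$-function of $G_2$. \emph{J. Inst. Math. Jussieu} 14, 2015.
\bibitem{JR} D.~Jiang and S.~Rallis. Fourier coefficients of Eisenstein series of the exceptional group of type $G_2$. \emph{Pacific J. Math.} 181, 1997.
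\bibitem{Ke} G.~Kempf. Instability in invariant theory. \emph{Ann. of Math.} 108, 1978.
\bibitem{LM} E.~Lapid and Z.~Mao. A conjecture on Whittaker--Fourier coefficients of cusp forms. \emph{J. Number Theory} 146, 2015.
\bibitem{LMM} I.~Losev, L.~Mason-Brown and D.~Matvieievskyi. Unipotent ideals and Harish-Chandra bimodules. arXiv:2108.03453.
\bibitem{Lu85} G.~Lusztig. Cells in affine Weyl groups. \emph{Adv. Stud. Pure Math.} 6, 1985.
\bibitem{Lu92} G.~Lusztig. A unipotent support for irreducible representations. \emph{Adv. Math.} 94, 1992.
\bibitem{Lu03} G.~Lusztig. \emph{Hecke algebras with unequal parameters}. CRM Monograph Series 18, 2003.
\bibitem{MM} L.~Mason-Brown and D.~Matvieievskyi. Unipotent ideals for spin and exceptional groups. \emph{J. Algebra} 615, 2023.
\bibitem{Ma} A.~Mathas. On the left cell representations of Iwahori--Hecke algebras of finite Coxeter groups. \emph{J. London Math. Soc.} 54, 1996.
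\bibitem{MW} C.~M{\oe}glin and J.-L. Waldspurger. Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques. \emph{Math. Z.} 196, 1987.
\bibitem{Os} V.~Ostrik. On the equivariant $K$-theory of the nilpotent cone. \emph{Represent. Theory} 4, 2000.
\bibitem{PSR} I.~Piatetski-Shapiro and S.~Rallis. A new way to get Euler products. \emph{J. Reine Angew. Math.} 392, 1988.
\bibitem{Sak} Y.~Sakellaridis. Spherical functions on spherical varieties. \emph{Amer. J. Math.} 135, 2013.
\bibitem{Seg} A.~Segal. A family of new-way integrals for the standard $\mathcal L$-function of cuspidal representations of the exceptional group of type $G_2$. \emph{Int. Math. Res. Not.}, 2017.
\bibitem{So} W.~Soergel. Kategorie $\mathcal O$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe. \emph{J. Amer. Math. Soc.} 3, 1990.
\bibitem{Tak} Y.~Takanashi. Endoscopic description of the local Langlands correspondence for $\mathrm G_2$. arXiv:2609.19439.
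\bibitem{Tay} J.~Taylor. Generalised Gelfand--Graev representations in small characteristics. arXiv:1408.1643.
\bibitem{Xi} W.~Xiong. On certain Fourier coefficients of Eisenstein series on $G_2$. \emph{Pacific J. Math.} 289, 2017.
\end{thebibliography}
\end{document}
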